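\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\sub}{\subset}
\newcommand{\id}{\mathrm{id}}
\newcommand{\opp}{\mathrm{op}}
\newcommand{\nuc}{\mathrm{nuc}}
\newcommand{\Hf}{{\mathfrak H}}
\newcommand{\Kf}{{\mathfrak K}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Lc}{{\mathcal L}}
\newcommand{\Mc}{{\mathcal M}}
\newcommand{\Nc}{{\mathcal N}}
\newcommand{\Oc}{{\mathcal O}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\C}{{\mathbb C}}
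\newcommand{\N}{{\mathbb N}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\title[Cuntz-Pimsner algebras without nuclearity]
{On the classification of certain Cuntz-Pimsner algebras without nuclearity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Kumjian showed that the Cuntz-Pimsner algebra $\Oc_E$ of the bimodule
$E=\Hf\ot_\C A$, formed from a faithful essential representation $\pi$
of a separable unital C*-algebra $A$, is simple and purely infinite.
He classified these algebras for nuclear $A$ satisfying the UCT.
We prove, for arbitrary $A$, that $\Oc_E$ is independent of $\pi$ and
that $\Oc_E\cong A$ if and only if $A$ is simple and purely infinite.
For exact coefficient algebras we give a necessary and sufficient
condition for two such algebras to be isomorphic. It comes from an
extension of the Kirchberg-Phillips Theorem to exact C*-algebras, in
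which $KK$-theory is supplemented by the kernels of the maps
$A\omax C\ra A\ot_{\min}C$. We also obtain a separable exact simple
purely infinite C*-algebra which is not isomorphic to its opposite.
\end{abstract}
\maketitle

Pimsner's construction \cite{pm} has become a standard way of embedding
a C*-algebra in a simple one without changing its $K$-theory. The basic
case is due to Kumjian \cite{ku}. Starting from a separable unital
C*-algebra $A$ and a faithful unital representation $\pi$ on a separable
Hilbert space $\Hf$ whose image contains no nonzero compact operator, he
proved that the algebra $\Oc_E$ of the bimodule $E=\Hf\ot_\C A$ is simple
and purely infinite. When $A$ is nuclear and satisfies the UCT, he
deduced from the Kirchberg-Phillips Theorem that $\Oc_E$ is determined by
$(K_*(A),[1_A])$ (see \cite[Theorems 2.8 and 3.1]{ku}). The
$KK$-theoretic form of the Kirchberg-Phillips Theorem (see \cite{ph})
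removes the UCT, at the price of replacing $K$-theory by $KK$-equivalence.
Nuclearity is a more serious matter, for without it $\Oc_E$ is not
nuclear and the classification theorem does not apply.

In this paper we treat the nonnuclear case. For every separable unital
$A$ we show that $\Oc_E$ does not depend on $\pi$, so that it may be
written $\Oc(A)$, and that $\Oc(A)\cong A$ precisely when $A$ is simple
and purely infinite (Theorem \ref{absorb}). Thus Kumjian's algebras are
\emph{all} of the separable unital simple purely infinite C*-algebras,
and each of these is isomorphic to its reduced free product with
$\Oc_\infty$ (taken with the vacuum state). Now put
$$
\Nc(A,C)=\ker(A\omax C\ra A\ot_{\min} C).
$$
Call a unital $*$-homomorphism $A\ra B$ a weak equivalence if it is a
$KK$-equivalence and identifies $\Nc(A,C)$ with a full hereditary
subalgebra of $\Nc(B,C)$ for every unital $C$. The second condition is
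vacuous for nuclear algebras. We prove that a weak equivalence between
separable unital exact simple purely infinite C*-algebras is
approximately unitarily equivalent to an isomorphism (Theorem
\ref{rigid}). Our main result follows: for exact $A$ and $B$ one has
$\Oc(A)\cong\Oc(B)$ if and only if $A$ and $B$ are joined by a chain of
weak equivalences of exact algebras (Theorem \ref{main}).

Much is now known about the simplicity of Cuntz-Pimsner algebras (see
\cite{ms} and its references). The work closest to Theorem \ref{absorb},
however, concerns selflessness. For $A$ simple and purely infinite and
$\pi$ cyclic, the proof of Ozawa's \cite[Theorem 3]{oz} embeds $\Oc_E$ in
an ultrapower of $A$ by a map which fixes $A$; this property is developed
in \cite{gj} under the name Toeplitz selflessness. We add the uniqueness
statement which turns such an embedding into an isomorphism. Isomorphisms
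of purely infinite reduced free products are derived in \cite[\S 4]{go}
for nuclear algebras satisfying the UCT. For tracial reduced free
products there are nonnuclear isomorphism theorems due to Hirshberg and
Phillips \cite{hp}, to Shlyakhtenko (see the account in \cite{eln}) and
to Elliott, Li and Niu \cite{eln}. The nuclear case of Theorem
\ref{rigid} is a form of the Kirchberg-Phillips Theorem (see
\cite[Proposition 6.21]{bg}, and \cite{sc} for a stably finite analogue).
We do not give a new proof of that case, since we use Kirchberg's
classification of nuclear embeddings.

In \S\ref{pre} we deduce the independence of $\pi$ from Voiculescu's
theorem, show that $A\sub\Oc(A)$ is a weak equivalence and state the
results we quote. In \S\ref{abs} we construct unitaries which almost
commute with $A$ and move one family of creation operators to another.
The starting point is R\o rdam's use of the Rokhlin property of the shift
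in \cite{r1}; commutation with $A$ is arranged by means of a quasicentral
approximate unit. In \S\ref{weak} we compare the relative commutants of
$A$ and $B$ in an ultrapower. They agree modulo certain simple purely
infinite ideals, and $KK$-theory controls these ideals. In \S\ref{app} we
prove the classification theorem, discuss free products and construct an
algebra which is not isomorphic to its opposite.

The following conventions are in force. Between C*-algebras $\ot$ is the
minimal tensor product, and $\Kc=\Kc(\ell^2)$ has matrix units $e_{ij}$.
Nuclear maps are completely positive but need not be contractive.
Equivalence of projections is Murray-von Neumann equivalence. We write
$D_\om$ for the ultrapower of $D$ along a free ultrafilter on a countable
set; an ultrapower of an ultrapower is again of this form. By
\emph{saturation} we mean the usual diagonal argument (see
\cite[Lemma A.1]{ki}): countably many norm conditions on countably many
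bounded unknowns in an ultrapower can be met exactly if any finitely many
can be met approximately.

We also use the basic facts about a simple purely infinite C*-algebra $J$
(see \cite{cu} and \cite[\S\S 4.1, 6.2]{r2}). Its stabilization,
ultrapowers and nonzero hereditary subalgebras are simple and purely
infinite, and it has real rank zero. Any projection is equivalent to a
proper subprojection of any nonzero projection. The group $K_0(J)$ is the
set of equivalence classes of nonzero projections. If $q\in J$ is a
nonzero projection, then every class in $K_1(J)\cong K_1(qJq)$ is
represented by a unitary of $qJq$.

\section{Preliminaries}\label{pre}

Let $A$ be a separable unital C*-algebra. A unital representation $\pi$
of $A$ on a separable Hilbert space $\Hf$ is \emph{ample} if it is
faithful and $\pi(A)\cap\Kc(\Hf)=\{0\}$.

\begin{df}
Let $D$ be a C*-algebra containing $A$ unitally. A $\pi$-family in $D$ is
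a linear map $\xi\mapsto s_\xi$ from $\Hf$ to $D$ such that
$$
s_\xi^*as_\eta=\lb\xi,\pi(a)\eta\rb1
\qquad(a\in A,\ \xi,\eta\in\Hf).
$$
Two $\pi$-families $s,t$ are orthogonal if $s_\xi^*t_\eta=0$ for all
$\xi,\eta$.
\end{df}

Expanding $x^*x$ for $x=as_\xi-s_{\pi(a)\xi}$ shows that
$as_\xi=s_{\pi(a)\xi}$. So $\xi\ot a\mapsto s_\xi a$ is a Toeplitz
representation of $E=\Hf\ot_\C A$. For ample $\pi$ we have $\Oc_E=\Tc_E$
(see \cite[Proposition 2.1]{ku}). Hence, by \cite[Theorem 3.4]{pm},
$\Oc_E$ is the universal C*-algebra generated by $A$ and a $\pi$-family
$s$. We denote it by $\Oc_\pi$. It is the closed span of the elements
$s_{\xi_1}\cdots s_{\xi_m}as_{\eta_n}^*\cdots s_{\eta_1}^*$, and
compression to the vacuum is a conditional expectation onto $A$. It is
simple and purely infinite by \cite[Theorem 2.8]{ku}, and it is exact
when $A$ is, by \cite{ds}.

\begin{pro}\label{indep}
If $\pi$ and $\pi'$ are ample, then $\Oc_\pi\cong\Oc_{\pi'}$.
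\end{pro}
\begin{proof}
Let $j:\Kc(\Hf)\ra\Oc_\pi$ be the $*$-homomorphism which sends the rank
one operator $\theta_{\xi,\eta}$ to $s_\xi s_\eta^*$. Since $\pi$ is
ample and $aj(k)=j(\pi(a)k)$, the formula $\gamma(\pi(a)+k)=a+j(k)$
defines a unital $*$-homomorphism on $G=\pi(A)+\Kc(\Hf)$. We have
$$
s_\xi^*s_\eta=\lb\xi,\eta\rb1,\qquad \gamma(g)s_\xi=s_{g\xi},\qquad
\gamma(\theta_{\xi,\eta})=s_\xi s_\eta^* .
$$
Conversely, if a pair $(\gamma,s)$ satisfies these relations, then
$(\gamma\circ\pi,s)$ satisfies the relations of $\Oc_\pi$ and determines
$\gamma$ by the same formula. So $\Oc_\pi$ is universal for the displayed
relations, which involve only the subalgebra $G\sub\Lc(\Hf)$. By
Voiculescu's theorem (see \cite[\S 1.7]{bo}) we may conjugate $\pi'$ by a
unitary so that $\pi'(a)-\pi(a)$ is compact for all $a$. Then $\pi$ and
$\pi'$ give the same $G$.
\end{proof}

We write $\Oc(A)$ for this algebra when only its isomorphism class matters.

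\begin{df}\label{we}
A unital $*$-homomorphism $\ph:A\ra B$ between separable unital
C*-algebras is a weak equivalence if
\begin{itemize}
\item[i.] $\ph$ is a $KK$-equivalence, and
\item[ii.] for every unital C*-algebra $C$, the map $\ph\ot\id_C$ carries
$\Nc(A,C)$ isomorphically onto a full hereditary subalgebra of $\Nc(B,C)$.
\end{itemize}
\end{df}

\begin{lem}\label{two}
Let $\ph:A\ra B$ be a weak equivalence and let $\psi:B\ra B'$ be a unital
$*$-homomorphism, with $B'$ separable. Then $\psi$ is a weak equivalence
if and only if $\psi\circ\ph$ is.
\end{lem}
\begin{proof}
Only (ii) for $\psi$, given (ii) for $\psi\circ\ph$, needs comment. Let
$I\ra I'\ra I''$ be the induced maps of kernels. The kernel of the second
map meets the full hereditary subalgebra $I$ trivially, so it is zero and
we may write $I\sub I'\sub I''$. Then $I'$ is full in $I''$ because $I$
is. Since $I'$ is the closed span of $I'II'$ and $II''I\sub I$, we have
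$I'I''I'\sub I'$.
\end{proof}

\begin{pro}\label{incl}
For ample $\pi$ the inclusion $A\sub\Oc_\pi$ is a weak equivalence.
\end{pro}
\begin{proof}
It is a $KK$-equivalence by \cite[Corollary 4.5]{pm}. The conditional
expectation shows that $A\omax C\sub\Oc_\pi\omax C$. Let $I=\Nc(A,C)$.
Compression of $A\omax C$ by $s_\xi\ot1$ is a slice map, so it factors
through $A\ot C$. Applying it to $x^*x$ gives $x(s_\xi\ot1)=0$ for all
$x\in I$. In view of the spanning set above, $I$ is hereditary in
$\Oc_\pi\omax C$.

Let $Q$ be the quotient of $\Oc_\pi\omax C$ by the ideal generated by
$I$. It remains to show that $Q\ra\Oc_\pi\ot C$ is injective. The map
$A\omax C\ra Q$ factors through $A\ot C$, and
$\xi\ot y\mapsto(s_\xi\ot1)y$ is a Toeplitz representation in $Q$ of the
$(A\ot C)$-bimodule $E\ot C=\Hf\ot_\C(A\ot C)$. The Fock space of
$E\ot C$ is the exterior tensor product of that of $E$ with $C$, so
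$\Tc_{E\ot C}=\Oc_\pi\ot C$. The universal property therefore gives a map
$\Oc_\pi\ot C\ra Q$, which is the required inverse.
\end{proof}

We shall use three known results. The first is the one-sided form of
Elliott's intertwining argument (see \cite[Proposition 2.3.5]{r2}).

\begin{pro}\label{ell}
Let $A\sub B$ be a unital inclusion of separable C*-algebras. If there is
a unitary $u\in B_\om\cap A'$ with $uBu^*\sub A_\om$, then the inclusion
is approximately unitarily equivalent to an isomorphism.
\end{pro}

The second is Kirchberg's characterization of nuclear maps (see
\cite[\S 3.8]{bo}).

\begin{pro}\label{crit}
Let $A$ be unital and let $\theta:A\ra R$ be completely positive.
\begin{itemize}
\item[i.] $\theta$ is nuclear if and only if
$\theta\ot\id:A\omax C\ra R\omax C$ vanishes on $\Nc(A,C)$ for every
unital $C$.
\item[ii.] If $R\sub\Lc(\Kf)$ is a von Neumann algebra and
$a\ot c\mapsto\theta(a)c$ vanishes on $\Nc(A,R')$, then $\theta$ is a
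point-ultraweak limit of maps which factor completely positively through
matrix algebras.
\end{itemize}
\end{pro}

The third is Kirchberg's classification of nuclear embeddings (see
\cite[Theorem 8.3.3]{r2}, or \cite[Theorems A, B and Corollary 9.8]{ga}).
It involves Skandalis' groups $KK_\nuc(A,D)$. These are functorial for
Kasparov products (see \cite{sk}), so a $KK$-equivalence $A\ra B$ induces
a bijection $KK_\nuc(B,D)\ra KK_\nuc(A,D)$.

\begin{thm}\label{kirch}
Let $A$ be separable, unital and exact and let $D$ be unital, simple and
purely infinite. Every element of $KK_\nuc(A,D)$ which takes $[1_A]$ to
$[1_D]$ is the class of a unital injective nuclear $*$-homomorphism. Two
such $*$-homomorphisms with the same class are approximately unitarily
equivalent.
\end{thm}

We also need a variant of Kirchberg's theorem that nuclear maps on a
simple purely infinite algebra are approximately inner (cf.\
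\cite[\S 6.3]{r2}). The proof is the usual one and does not use exactness.

\begin{lem}\label{dom}
Let $D$ be unital, simple and purely infinite and put $R=(\Kc\ot D)_\om$.
Let $B$ be separable, unital, simple and infinite dimensional, and let
$\rho:B\ra\Mc(\Kc\ot D)\sub\Mc(R)$ be a unital $*$-homomorphism. Let $h$
be either $1$ or a positive element of $R$ of norm one which commutes
with $\rho(B)$. Then for every nuclear map $\theta:B\ra R$ there is
$v\in R$ with $hv=v$ and $v^*\rho(b)v=\theta(b)$ for all $b\in B$.
\end{lem}
\begin{proof}
By saturation it is enough to solve the equations approximately for $b$
in a finite set containing $1$. Fix a pure state $f$ of $B$. We may
assume that $\theta$ factors through a matrix algebra. Taking the square
root of a Choi matrix, we can then write
$\theta(b)=\sum_{i,j}\alpha(b)_{ij}r_i^*r_j$ with $\alpha:B\ra M_n$
completely positive and $r_i\in R$. The GNS representation of $f$ is
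ample, so by Glimm's lemma (see \cite[Proposition 1.7.1]{bo}) we may
further assume that $\alpha(b)_{ij}=f(c_i^*bc_j)$ with $c_i\in B$.

Choose a projection $e\in R$ with $er_i\approx r_i$ for all $i$. By
excision \cite{aap} there is a positive $a\in B$ of norm one with
$aca\approx f(c)a^2$ for the finitely many elements $c=c_i^*bc_j$ in
question. Since $B$ is simple, the product map on $C^*(1,h)\ot B$ is
injective, so $\|h\rho(a)\|=1$. Hence for $0<\delta<1$ there is $w\in R$
with $w^*w=e$ and $ww^*$ in the hereditary subalgebra of $R$ determined
by $(h\rho(a)-1+\delta)_+$. Then $\|hw-w\|\le\delta$ and
$\|\rho(a)w-w\|\le\delta$, so $w^*\rho(c)w\approx f(c)e$. The element
$v=\sum_i\rho(c_i)wr_i$ is an approximate solution.
\end{proof}

\section{$\Oc_E\cong A$ when $A$ is simple and purely infinite}\label{abs}

We begin with two lemmas about matrices. Tensor powers of a matrix
algebra are included in one another by $x\mapsto x\ot1$. Let
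$U_0\in M_2$ be the unitary which exchanges the two basis vectors. The
first lemma is a case of the stability of the shift used in \cite{r1}; we
recall the argument.

\begin{lem}\label{stable}
For every $\ep>0$ there are $m\ge1$ and a unitary $v\in M_2^{\ot m}$ with
$\|U_0\ot v-v\|<\ep$.
\end{lem}
\begin{proof}
Let $n$ be a power of $2$ with $4/n<\ep/2$. Choose unitaries
$y_0,\dots,y_n\in M_2^{\ot n}$ with $y_0=U_0^{\ot n}$, $y_n=1$ and
$\|y_{i+1}-y_i\|\le4/n$. Put $x_i=U_0^{\ot i}\ot y_i\in M_2^{\ot2n}$.
Then $x_n=x_0$ and $\|U_0\ot x_i-x_{i+1}\|\le4/n$ for $i<n$. By the
Rokhlin property of the shift (see \cite{bkrs} or
\cite[Proposition 5.1.3]{r2}), some tensor power of $M_2$ contains
projections $p_0,\dots,p_{n-1},p_n=p_0$ with $\sum_{i<n}p_i=1$ and
$\|1\ot p_i-p_{i+1}\|<\ep/2n$. After shifting them $2n$ places we may
assume that they commute with $M_2^{\ot2n}$. Then $v=\sum_{i<n}x_ip_i$ is
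unitary, and $U_0\ot v=\sum_{i<n}(U_0\ot x_i)(1\ot p_i)$ is within
$\ep/2+4/n$ of $\sum_{i<n}x_{i+1}p_{i+1}=v$.
\end{proof}

We need to join $1$ to such an almost fixed point by a path along which
$x\mapsto U_0\ot x$ is almost a translation. To avoid a determinant
obstruction we tensor everything with its complex conjugate. Put
$U=U_0\ot\overline{U_0}\in M_4$.

\begin{lem}\label{path}
For every $\ep>0$ there are $N\in\N$ and a continuous path of unitaries
$V(r)$, $r\ge0$, with $V(0)=1$ and the following properties:
\begin{itemize}
\item[i.] $V(r)\in M_4^{\ot n}$ whenever $r\le n$;
\item[ii.] $V$ is constant on $[N,\infty)$;
\item[iii.] $\|V(r+1)-U\ot V(r)\|\le\ep$ for all $r\ge0$.
\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{stable} there is a unitary $v\in M_2^{\ot m}$ with
$U_0\ot v=e^{ik}v$, where $k=k^*\in M_2^{\ot(m+1)}$ and $\|k\|\le\ep/2$.
For a unitary $x\in M_2^{\ot n}$ let $\kappa(x)=x\ot\overline x$,
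regarded as an element of $M_4^{\ot n}$ by pairing corresponding tensor
factors. This is compatible with the inclusions, $\det\kappa(x)=1$ and
$\kappa(U_0\ot x)=U\ot\kappa(x)$. Choose unitary paths $\alpha$ from $1$
to $U_0$ in $M_2$ and $\beta$ from $1$ to $v$ in $M_2^{\ot m}$. Define
$W$ on the boundary of the unit square by
\begin{align*}
W(0,r)&=\kappa(\alpha(r)),& W(1,r)&=\kappa(e^{irk}v),\\
W(\tau,0)&=\kappa(\beta(\tau)),& W(\tau,1)&=U\ot\kappa(\beta(\tau)).
\end{align*}
These formulas agree at the corners. The special unitary group of
$M_4^{\ot(m+1)}$ is simply connected, so $W$ extends continuously to the
square. Extend it to $[0,1]\times[0,\infty)$ by the rule
$W(\tau,r+1)=U\ot W(\tau,r)$. Then $W$ is uniformly continuous and
$W(1,\cdot)$ is $\ep$-Lipschitz. For $r\le n$ we have
$W(0,r)\in M_4^{\ot n}$ and $W(\tau,r)\in M_4^{\ot(m+n)}$.

Choose an integer $d\ge2$ such that $W$ changes by at most $\ep$ when
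each variable changes by at most $1/d$. Put $N=md+d+1$ and
$V(r)=W(\tau(r),g(r))$, where
$$
\tau(r)=\min\{1,\max\{0,r/d-m\}\},\qquad g(r)=(1-1/d)\min\{r,N\}.
$$
If $r\le md$, then $\tau(r)=0$ and $g(r)\le r$; otherwise $g(r)\le r-m$.
This gives (i), and (ii) is clear. For (iii) we compare
$W(\tau(r+1),g(r+1))$ with $W(\tau(r),g(r)+1)$. If $r\le N-1$,
corresponding arguments differ by at most $1/d$. If $r\ge N-1$, the first
arguments are both $1$ and the second differ by at most $1$.
\end{proof}

In the next lemma $A$ is an arbitrary separable unital C*-algebra.

\begin{lem}\label{flip}
Let $\pi$ be ample and let $s^1,\dots,s^4$ be mutually orthogonal
$\pi$-families in $D\supset A$. Then there are unitaries $u_k\in D$ such
that $\|[u_k,a]\|\ra0$ for all $a\in A$ and
$u_ks^1_\xi u_k^*\ra s^2_\xi$ for all $\xi\in\Hf$.
\end{lem}
\begin{proof}
Choose an orthonormal basis $\delta_1,\dots,\delta_4$ of $\C^4$ with
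$U\delta_1=\delta_2$. Then $s_{\xi\ot\delta_i}=s^i_\xi$ defines a
$(\pi\ot1)$-family indexed by $\Hf\ot\C^4$. It generates a copy of
$\Oc_\infty$, which we represent faithfully by creation operators on
$$
\bigoplus_{n\ge0}(\Hf\ot\C^4)^{\ot n}
=\bigoplus_{n\ge0}\Hf^{\ot n}\ot(\C^4)^{\ot n}.
$$
For $n\ge1$ let $j_n:\Kc(\Hf^{\ot n})\ot M_4^{\ot n}\ra\Oc_\infty$ be the
canonical embedding: $j_n(x)$ acts as $x\ot1$ in degrees at least $n$ and
as $0$ in lower degrees. In $D$ we have
\begin{equation}\label{comm}
[a,j_n(x)]=j_n([\pi(a)\ot1,x])\qquad(a\in A),
\end{equation}
where $\pi(a)$ acts on the first copy of $\Hf$. For $x$ of rank one this
follows from $as^i_\xi=s^i_{\pi(a)\xi}$, and the general case follows by
linearity and continuity.

Fix $\ep>0$ and take $N$ and $V$ from Lemma \ref{path}. For $n\ge0$ and
$t\in[0,1]^n$ put
$$
\ell_n(t)=\min\bigl(\{N,n\}\cup\{i-1+Nt_i:1\le i\le n\}\bigr),
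\qquad F_n(t)=V(\ell_n(t))\in M_4^{\ot n}.
$$
We have $\ell_{n+1}(1,t)=\min\{N,\ell_n(t)+1\}$, and therefore
\begin{equation}\label{shift}
\|F_{n+1}(1,t)-U\ot F_n(t)\|\le\ep .
\end{equation}
Also $\ell_n(t_1,\dots,t_n)=\ell_{n-1}(t_1,\dots,t_{n-1})$ if $n>N$ or if
some $t_i=0$. Hence
$$
f_n(t_1,\dots,t_n)=F_n(t_1,\dots,t_n)-F_{n-1}(t_1,\dots,t_{n-1})
$$
defines an element of $C_0(0,1]^{\ot n}\ot M_4^{\ot n}$, which is zero
for $n>N$.

Given a positive contraction $e\in\Lc(\Hf)$ of finite rank, let $f_n(e)$
be the image of $f_n$ under the $*$-homomorphism
$g_1\ot\cdots\ot g_n\ot x\mapsto g_1(e)\ot\cdots\ot g_n(e)\ot x$, and set
$$
u(e)=1+\sum_{n=1}^Nj_n(f_n(e))\in\Oc_\infty .
$$
Fix an orthonormal basis of eigenvectors of $e$. If
$\eta=\eta_1\ot\cdots\ot\eta_n$ is a product of basis vectors with
eigenvalues $t=(t_1,\dots,t_n)$, then the sum telescopes on
$\eta\ot(\C^4)^{\ot n}$ and $u(e)$ acts there as $F_n(t)$. So $u(e)$ is
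unitary. If $e\xi=\xi$, then for $z\in(\C^4)^{\ot n}$ we have
$$
(u(e)s^1_\xi-s^2_\xi u(e))(\eta\ot z)
=(\xi\ot\eta)\ot\bigl(F_{n+1}(1,t)-U\ot F_n(t)\bigr)(\delta_1\ot z).
$$
Distinct $\eta$ give orthogonal vectors, so \eqref{shift} yields
$\|u(e)s^1_\xi-s^2_\xi u(e)\|\le\ep\|\xi\|$.

Let $\Hf_0\sub\Hf$ be finite dimensional. Taking convex combinations of
finite rank projections whose ranges contain $\Hf_0$, we obtain an
approximate unit $(e_k)$ of $\Kc(\Hf)$ which is quasicentral for $\pi(A)$
and acts as the identity on $\Hf_0$. The functions $f_n$ do not depend on
$k$. Approximating them by sums of elementary tensors and using
\eqref{comm}, we get $\|[a,u(e_k)]\|\ra0$ for all $a\in A$. Since $\ep$
and $\Hf_0$ were arbitrary and $A$ and $\Hf$ are separable, the lemma
follows.
\end{proof}

The first step of the next proof, the existence of $\pi$-families in
$A_\om$, is in essence known (cf.\ \cite[Theorem 3]{oz}).

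\begin{thm}\label{absorb}
Let $A$ be a separable unital C*-algebra and let $\pi$ be ample. If $A$
is simple and purely infinite, then the inclusion $A\sub\Oc_\pi$ is
approximately unitarily equivalent to an isomorphism. Hence
$\Oc(A)\cong A$ if and only if $A$ is simple and purely infinite.
\end{thm}
\begin{proof}
Let $(\zeta_i)$ be an orthonormal basis for the space of
$\pi^\infty=\pi\oplus\pi\oplus\cdots$. Apply Lemma \ref{dom} with
$B=D=A$, $\rho(a)=1\ot a$, $h=e_{11}\ot1$ and
$\theta(a)=\sum_{i,j\le n}\lb\zeta_i,\pi^\infty(a)\zeta_j\rb e_{ij}\ot1$.
The resulting $v$ is a row $(t_1,\dots,t_n)$ over $A_\om$ with
$t_i^*at_j=\lb\zeta_i,\pi^\infty(a)\zeta_j\rb1$. By saturation there is
an infinite sequence with this property. Thus $A_\om$ contains mutually
orthogonal $\pi$-families $t^1,t^2,\dots$.

Let $B=\Oc_\pi$, with canonical family $s$, and let $\xi,\eta\in\Hf$ be
unit vectors. For $y\in A_\om$ the element $s_\xi^*ys_\xi\in B_\om$ is a
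scalar, and this defines a state $f_\xi$ of $A_\om$. So
$$
\sum_k\|s_\xi^*t^k_\eta\|^2=\sum_kf_\xi\bigl(t^k_\eta(t^k_\eta)^*\bigr)\le1 .
$$
Hence $t^k,t^{k+1},t^{k+2}$ become orthogonal to $s$ as $k\ra\infty$. By
saturation (with unknowns represented by sequences in $A$), there are
three $\pi$-families in $A_\om$ which are orthogonal to each other and to
$s$. Lemma \ref{flip} in $B_\om$ and saturation now give a unitary
$u\in B_\om\cap A'$ with $us_\xi u^*\in A_\om$ for all $\xi$. Then
$uBu^*\sub A_\om$ and Proposition \ref{ell} applies. The ``only if'' part
of the last assertion is \cite[Theorem 2.8]{ku}.
\end{proof}

\section{A weak equivalence is a limit of isomorphisms}\label{weak}

Throughout this section $A\sub B$ is a unital inclusion of separable
exact simple purely infinite C*-algebras which is a weak equivalence. In
the lemmas we also fix a unital simple purely infinite C*-algebra $D$,
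not necessarily separable, and a unital $*$-homomorphism
$\rho:B\ra\Mc(\Kc\ot D)$. Put $R=(\Kc\ot D)_\om$ and
$$
R_B=R\cap\rho(B)',\qquad
J_B=\{x\in R_B: b\mapsto x^*\rho(b)x\text{ is a nuclear map }B\ra R\}.
$$
Define $R_A$ and $J_A$ in the same way from $\rho|_A$, so that
$R_B\sub R_A$. Our goal is to show that $R_A$ and $R_B$ have the same
equivalence classes of projections.

We shall use the following observation. Suppose that
$v^*\rho(b)v=\theta(b)$ for all $b$. If $\theta$ is a $*$-homomorphism,
then $\rho(b)v=v\theta(b)$. If $\theta(b)=x^*x\rho(b)$ with $x\in R_B$,
then $\rho(b)v=v\rho(b)$. In each case, if $y$ is the difference of the
two sides, then $y^*y$ expands to $0$.

\begin{lem}\label{ideal}
$J_A$ and $J_B$ are essential ideals in $R_A$ and $R_B$ respectively.
They are simple and purely infinite, and $J_B=J_A\cap R_B$.
\end{lem}
\begin{proof}
By Proposition \ref{crit}(i), an element $x\in R_B$ lies in $J_B$ if and
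only if, for every unital $C$,
$$
(\rho\ot\id)(\Nc(B,C))\,(x\ot1)=0\quad\text{in }R\omax C.
$$
Since $x\ot1$ commutes with the range of $\rho\ot\id$, this condition
defines a closed two-sided ideal of $R_B$. The same applies to $A$. As
$\Nc(A,C)$ generates $\Nc(B,C)$ as an ideal, we also get
$J_B=J_A\cap R_B$.

The algebra $R$ contains a copy of $M_2\ot\Oc_2$, and $B$ embeds unitally
in $\Oc_2$ by Kirchberg's embedding theorem (see
\cite[Theorem 6.3.11]{r2}). Apply Lemma \ref{dom}, with $h=1$, to the
resulting map $B\ra1\ot\Oc_2\sub R$. By the observation above,
$v(M_2\ot1)v^*$ is a copy of $M_2$ in $J_B$. So $J_B$ is neither $0$ nor
$\C$.

Now let $h\in R_B$ be positive of norm one and let $x\in J_B$. Apply
Lemma \ref{dom} to $\theta(b)=x^*x\rho(b)$. We obtain $v\in R_B$ with
$v^*hv=v^*v=x^*x$; in particular $v\in J_B$. It follows that $J_B$ is
essential, simple and purely infinite (see
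\cite[Proposition 4.1.1]{r2}). The proof for $J_A$ is the same.
\end{proof}

\begin{lem}\label{sum}
$R_A=R_B+J_A$. Hence $R_B/J_B=R_A/J_A$.
\end{lem}
\begin{proof}
Let $x\in R_A$ be a contraction. We first solve the problem in the
bidual $M=R^{**}\sub\Lc(\Kf)$. Put $C=M'$, let $\sigma$ be the
representation $b\ot c\mapsto\rho(b)c$ of $B\omax C$, and let
$P=\sigma(B\omax C)''$. Then $P'=M\cap\rho(B)'$. Since $\Nc(A,C)$ is
hereditary in $B\omax C$, the weak closure of $\sigma(\Nc(A,C))$ is $pPp$
for a projection $p\in P$. The element $x$ commutes with $\rho(A)$ and
$C$, hence with $pPp$. The commutant of $pPp$ on $p\Kf$ is $P'p$, so
there is a contraction $y_0\in P'$ with $y_0p=xp$.

The element $z=x-y_0$ lies in $M\cap\rho(A)'$ and annihilates
$\sigma(\Nc(A,C))$. So Proposition \ref{crit}(ii) applies to the map
$a\mapsto z^*z\rho(a)$. By Kaplansky's theorem, applied to Choi matrices,
this map is a point-ultraweak limit of nuclear maps $A\ra R$.

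Let $S$ be the set of triples $(y,k,\nu)$, where $\nu:A\ra R$ is nuclear
and $y,k\in R$ satisfy
\begin{equation}\label{cvx}
\|y\|\le1,\qquad\|k\|\le4,\qquad(x-y)^*(x-y)\le k .
\end{equation}
This set is convex. For finite sets $1\in F\sub A$ and $G\sub B$ consider
the affine map
$$
(y,k,\nu)\mapsto
\bigl(([y,\rho(b)])_{b\in G},\ (k\rho(a)-\nu(a))_{a\in F}\bigr)
$$
from $S$ to a finite direct sum of copies of $R$. Letting $y$ tend
$*$-strongly to $y_0$, with $k=(x-y)^*(x-y)$, we see that $0$ is in the
weak closure of its range. By the Hahn-Banach theorem $0$ is in the norm
closure.

Fix a nonzero projection $q\in J_A$. By Lemma \ref{dom} every nuclear
$\nu$ has the form $v^*\rho(\cdot)v$ with $qv=v$, and here
$\|v\|^2=\|\nu(1)\|$. So by saturation there are $y\in R_B$ and
$k,v\in R$ which satisfy \eqref{cvx}, $qv=v$ and
$k\rho(a)=v^*\rho(a)v$ for all $a\in A$. Taking adjoints shows that
$k\in R_A$. The map $a\mapsto k\rho(a)=v^*q\rho(a)qv$ is nuclear because
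$q\in J_A$. Hence $k^{1/2}\in J_A$, and $x-y\in J_A$ by \eqref{cvx}.
\end{proof}

\begin{lem}\label{kth}
The inclusion $J_B\sub J_A$ is bijective on $K_0$ and injective on $K_1$.
\end{lem}
\begin{proof}
Let $q\in R$ be a nonzero projection. By an embedding we mean a unital
injective nuclear $*$-homomorphism into $qRq$. Approximately unitarily
equivalent embeddings of a separable algebra are unitarily equivalent, by
saturation. Since $A\sub B$ is a $KK$-equivalence, Theorem \ref{kirch}
has the following consequences. Every embedding of $A$ extends to an
embedding of $B$. Two embeddings of $B$ are unitarily equivalent if their
restrictions to $A$ are approximately unitarily equivalent. The same
holds for $A\ot C(\T)\sub B\ot C(\T)$.

Let $q\in J_A$ be a nonzero projection. Extend $a\mapsto q\rho(a)$ to an
embedding $\theta$ of $B$ and write $\theta=v^*\rho(\cdot)v$ by Lemma
\ref{dom}. Then $v^*v=q$ and $\rho(b)v=v\theta(b)$, so $v\in J_A$ and
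$vv^*\in J_B$. This proves surjectivity on $K_0$.

Let $q,q'\in J_B$ be nonzero projections and let $w\in J_A$ satisfy
$w^*w=q$ and $ww^*=q'$. The embeddings $q\rho(\cdot)$ and
$w^*\rho(\cdot)w$ of $B$ agree on $A$. So there is a unitary $u\in qRq$
with $u^*w^*\rho(b)wu=q\rho(b)$ for all $b\in B$. Then $wu$ lies in $J_B$
and implements an equivalence of $q$ with $q'$. This proves injectivity
on $K_0$.

Finally, fix a nonzero projection $q\in J_B$. Every class in $K_1(J_B)$
is represented by a unitary $u\in qJ_Bq$ with spectrum $\T$ (for the zero
class take a suitable exponential). The $*$-homomorphism
$\theta_u:b\ot f\mapsto\rho(b)f(u)$ on $B\ot C(\T)$ is injective, since
$B$ is simple. It is nuclear by Proposition \ref{crit}(i), since
$\Nc(B\ot C(\T),C)=\Nc(B,C)\ot C(\T)$ and $q\in J_B$. Suppose that two
such unitaries $u,u'$ have the same class in $K_1(J_A)$. By Theorem
\ref{kirch} for $C(\T)$ they are approximately unitarily equivalent in
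$qJ_Aq$. So the restrictions of $\theta_u$ and $\theta_{u'}$ to
$A\ot C(\T)$ are approximately unitarily equivalent, and some unitary of
$qRq$ conjugates $\theta_u$ to $\theta_{u'}$. This unitary lies in
$qR_Bq=qJ_Bq$, whence $[u]=[u']$ in $K_1(J_B)$.
\end{proof}

The next lemma collects standard lifting arguments. Let $J$ be an ideal
in a C*-algebra $S$ and denote the quotient map by $x\mapsto\dot x$. For
projections $p,q\in S$ with $\dot p=\dot q$ put
$[p:q]=[(p,q)]-[(q,q)]$, computed in the algebra
$\{(x,y)\in S\oplus S:\dot x=\dot y\}$. The second coordinate map of this
algebra is a split surjection with kernel $J$, so $[p:q]\in K_0(J)$. If
$g\le q$ is a projection in $J$, then $[p:q-g]=[p:q]+[g]$.

\begin{lem}\label{lift}
Suppose that $J$ is essential, simple and purely infinite, and let
$p,q\in S$ be nonzero projections.
\begin{itemize}
\item[i.] A partial isometry from $\dot p$ to a subprojection of $\dot q$
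lifts to a partial isometry $v\in qSp$ for which $e=p-v^*v$ and
$f=q-vv^*$ are nonzero.
\item[ii.] If $\dot p=\dot q$ and $v\in qSp$ is a partial isometry
lifting $\dot p$, then $[p:q]=[p-v^*v]-[q-vv^*]$. If $[p:q]=0$, then $p$
and $q$ are equivalent in $S$.
\item[iii.] A projection of $S/J$ whose class is killed by
$\partial:K_0(S/J)\ra K_1(J)$ lifts to a projection of $S$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Take any lift $x\in qSp$. Since $p-x^*x$ lies in $pJp$, which has
real rank zero, there is a projection $e_0\in pJp$ with
$\|(p-e_0)(p-x^*x)(p-e_0)\|<1$. The polar part $v$ of $x(p-e_0)$ then
belongs to $qSp$ and is a lift. If $v\ne0$, replace it by $v-ve_1$, where
$e_1\le v^*v$ is a nonzero projection in $J$.

(ii) With $e,f$ as in (i), the partial isometry $(v,q-f)$ shows that
$[p-e:q-f]=0$, which gives the formula. If $[p:q]=0$, choose $v$ by (i).
Then $e$ and $f$ are nonzero projections of $J$ with the same class, so
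they are equivalent, and hence so are $p$ and $q$.

(iii) Let $r$ be the projection. Its class comes from $K_0(S)$. So for
some $m$ and $n$ the projection $r\oplus1_m\oplus0$ is homotopic to the
image of a projection in $M_n(\widetilde S)$, and therefore lifts to a
projection $P\in M_n(\widetilde S)$. Apply the polar part construction of
(i), which only uses real rank zero, to the ideal $M_n(J)$. It gives a
partial isometry $v$ lifting $0\oplus1_m\oplus0$ with $vv^*\le P$. Then
$P-vv^*$ lifts $r\oplus0$. A second application gives a partial isometry
$w$ lifting $r\oplus0$ with $w^*w\le P-vv^*$ and $ww^*\le1\oplus0$. The
projection $ww^*$ is the required lift.
\end{proof}

\begin{lem}\label{proj}
Every projection in $R_A$ is equivalent in $R_A$ to a projection in
$R_B$. Two projections in $R_B$ which are equivalent in $R_A$ are
equivalent in $R_B$.
\end{lem}
\begin{proof}
Let $p\in R_A$ be a nonzero projection. By Lemma \ref{sum} we may regard
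$\dot p$ as an element of $R_B/J_B$. The class
$\partial[\dot p]\in K_1(J_B)$ vanishes in $K_1(J_A)$, so it is zero by
Lemma \ref{kth}. By Lemma \ref{lift}(iii) there is a projection
$q\in R_B$ with $p-q\in J_A$. If $q=0$, replace it by a nonzero
projection of $J_B$. By Lemmas \ref{ideal} and \ref{kth} there is a
projection $g\in qJ_Bq$, $g\ne q$, with $[g]=-[p:q]$ in $K_0(J_A)$. Then
$[p:q-g]=0$, so $p$ is equivalent to $q-g\in R_B$.

Now let $p,q\in R_B$ be nonzero projections and let $w\in R_A$ satisfy
$w^*w=p$ and $ww^*=q$. By Lemmas \ref{sum} and \ref{lift}(i) there is a
partial isometry $v\in qR_Bp$ with $v-w\in J_A$ such that $e=p-v^*v$ and
$f=q-vv^*$ are nonzero; they lie in $J_B$. Lemma \ref{lift}(ii), applied
to $w^*v\in pR_Ap$, gives
$$
0=[p:p]=[e]-[w^*fw]=[e]-[f]\quad\text{in }K_0(J_A).
$$
By Lemma \ref{kth}, $e$ and $f$ are equivalent in $J_B$. So $p$ and $q$
are equivalent in $R_B$.
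\end{proof}

The two halves of Lemma \ref{proj} give existence and uniqueness of
extensions from $A$ to $B$, the latter by Connes' $2\times2$ matrix trick.

\begin{thm}\label{rigid}
Every weak equivalence between separable unital exact simple purely
infinite C*-algebras is approximately unitarily equivalent to an
isomorphism.
\end{thm}
\begin{proof}
Such a map is injective, so we may take it to be the inclusion $A\sub B$.
For every unital $C$ the map $A\omax C\ra B\omax C$ is injective on
$\Nc(A,C)$ and induces the inclusion $A\ot C\sub B\ot C$; hence it is
injective. By \cite[Proposition 3.6.6]{bo} there is a unital completely
positive map $B\ra A^{**}$ which is the identity on $A$. Since $A$ is
exact, it is locally reflexive (see \cite[Chapter 9]{bo}). So the
restriction of this map to a finite dimensional operator system $F\sub B$
is a point-ultraweak limit of completely positive contractions $F\ra A$.
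By convexity these may be chosen to converge in norm to the identity on
$F\cap A$. Let $F$ run through an increasing sequence whose union is
dense in $B$ and contains a dense subset of $A$. We obtain a unital
completely positive map $\Phi:B\ra A_\om$ which is the identity on $A$.

Put $D=A_\om$. The Stinespring module of $\Phi$ (see
\cite[Theorem 5.6]{la}) is a countably generated Hilbert $D$-module, and
its cyclic vector spans a direct summand isomorphic to $D$. Add to it the
module $\ell^2\ot D$, on which $B$ acts through a unital representation
on $\ell^2$. By Kasparov's stabilization theorem we obtain a unital
$*$-homomorphism $\rho:B\ra\Mc(\Kc\ot D)$ with
$p\rho(b)p=e_{11}\ot\Phi(b)$, where $p=e_{11}\ot1$. As $\Phi$ is
multiplicative on $A$, we have $p\in R_A$. By Lemma \ref{proj} there is
$w\in R_A$ with $w^*w=p$ and $ww^*\in R_B$. Then $\psi(b)=w^*\rho(b)w$
defines a unital $*$-homomorphism
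$$
\psi:B\ra pRp=(A_\om)_\om=A_{\om'}
$$
which is the identity on $A$; here $\om'$ is the product ultrafilter.

Now take instead $D=B_{\om'}$ and
$\rho(b)=b\oplus\psi(b)\oplus\psi(b)\oplus\cdots$. The projections
$e_{11}\ot1$ and $e_{22}\ot1$ lie in $R_B$, and $e_{21}\ot1\in R_A$. By
Lemma \ref{proj} they are equivalent in $R_B$. This means that there is a
unitary $u\in(B_{\om'})_\om$ with $ubu^*=\psi(b)$ for all $b\in B$. It
commutes with $A$ and conjugates $B$ into $(A_{\om'})_\om$, so
Proposition \ref{ell} applies.
\end{proof}

\section{Applications and concluding remarks}\label{app}

We can now replace nuclearity and the UCT in \cite[Theorem 3.1]{ku} by
exactness.

\begin{thm}\label{main}
Let $A$ and $B$ be separable unital exact C*-algebras. The following are
equivalent:
\begin{itemize}
\item[i.] $\Oc(A)\cong\Oc(B)$;
\item[ii.] there is a weak equivalence $A\ra\Oc(B)$;
\item[iii.] $A$ and $B$ are joined by a finite chain of weak
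equivalences, in either direction, between separable unital exact
C*-algebras.
\end{itemize}
Moreover, $\Oc(A)$ is, up to isomorphism, the only simple purely infinite
C*-algebra joined to $A$ by such a chain.
\end{thm}
\begin{proof}
Proposition \ref{incl} gives (i)$\Rightarrow$(ii)$\Rightarrow$(iii). For
(iii)$\Rightarrow$(i) it is enough to treat a single weak equivalence
$\ph:A\ra B$.

Suppose first that $\ph$ is injective, and let $\pi$ be an ample
representation of $B$. Then $\pi\circ\ph$ is ample, and by the universal
property $\ph$ extends to a unital $*$-homomorphism
$\Oc_{\pi\circ\ph}\ra\Oc_\pi$. This is a weak equivalence by Proposition
\ref{incl} and Lemma \ref{two}. Theorem \ref{rigid} and Proposition
\ref{indep} now give (i).

In general choose unital embeddings $\alpha:A\ra\Oc_2$ and
$\beta:B\ra\Oc_2$. Since $\Oc_2$ is nuclear and $KK$-contractible,
$(\ph,\alpha):A\ra B\oplus\Oc_2$ and $(\id,\beta):B\ra B\oplus\Oc_2$ are
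injective weak equivalences. So
$\Oc(A)\cong\Oc(B\oplus\Oc_2)\cong\Oc(B)$. The last assertion follows
from Theorem \ref{absorb}.
\end{proof}

\begin{rem}
If $A$ and $B$ are nuclear, a unit preserving $KK$-equivalence between
them is realized by a unital $*$-homomorphism $A\ra\Oc(B)$ (Theorem
\ref{kirch}), and this is a weak equivalence. So Theorem \ref{main}
contains the classification statement of \cite[Theorem 3.1]{ku}.

For a nonnuclear example, let $A$ be separable, unital and exact, and let
$I\ne A$ be a nuclear $KK$-contractible ideal for which $A\ra A/I$ is
semisplit. The extension remains exact under both tensor products, so
$\Nc(A,C)\cong\Nc(A/I,C)$ by the snake lemma. The quotient map is thus a
weak equivalence, and $\Oc(A)\cong\Oc(A/I)$.
\end{rem}

We turn to reduced free products, where exactness is not needed. Let $g$
denote the vacuum state on the Toeplitz algebra $\Tc$ or on $\Oc_\infty$.
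The identification of $\Oc_E$ with a free product is due to Shlyakhtenko
(see \cite[Proposition 3.4]{ku}). Part (ii) below is
\cite[Corollary 3.6]{ku} with nuclearity and the UCT removed.

\begin{cor}\label{free}
Let $A$ be a separable unital C*-algebra.
\begin{itemize}
\item[i.] If $A$ is simple and purely infinite and $f$ is any state of
$A$, then the reduced free products $(A,f)*(\Tc,g)$ and
$(A,f)*(\Oc_\infty,g)$ are isomorphic to $A$ as C*-algebras.
\item[ii.] If $\pi$ is ample and $E=\Hf\ot_\C A$, then $\Oc_E$ is
isomorphic to the reduced amalgamated free product $\Oc_E*_A\Oc_E$.
\end{itemize}
\end{cor}
\begin{proof}
In either free product in (i), the generating isometries satisfy
$s_i^*as_j=\delta_{ij}f(a)1$. Indeed, if $f(a)=0$, then $as_j$ maps the
free product Hilbert space into the span of the words which begin with a
letter from $A$, and $s_i^*$ annihilates these. So the free product is a
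quotient of $\Oc_\pi$, where $\pi$ is a multiple of the GNS
representation of $f$. This $\pi$ is ample and $\Oc_\pi$ is simple, so
(i) follows from Theorem \ref{absorb}. By Speicher's theorem (see
\cite[Proposition 3.5]{ku}), $\Oc_E*_A\Oc_E\cong\Oc_{\pi\oplus\pi}$, so
(ii) follows from Proposition \ref{indep}.
\end{proof}

Finally, we show that the kernels $\Nc(A,C)$ detect more than the failure
of nuclearity. The separable simple C*-algebras not isomorphic to their
opposites which were found by Phillips \cite{ph2} and by Phillips and
Viola \cite{pv} are stably finite, and the proofs use a trace. We know of
no earlier separable purely infinite example.

\begin{thm}\label{oppo}
There is a separable unital exact simple purely infinite C*-algebra $D$
such that $\C\ra D$ is a $KK$-equivalence and $D\not\cong D^\opp$.
\end{thm}
\begin{proof}
Let $X$ be the Poincar\'e homology sphere. It has no orientation
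reversing homeomorphism. Indeed, the Sylow $3$-subgroups of $\pi_1(X)$
have order $3$ and are conjugate, so such a map would lift to a lens
space with fundamental group $\Z/3$; this is impossible because $-1$ is
not a square modulo $3$. Let $Z$ be the separable stable continuous trace
algebra over $X$ whose Dixmier-Douady class is a generator $\delta$ of
$H^3(X,\Z)$. The class of $Z^\opp$ is $-\delta$, so $Z$ and $Z^\opp$ are
not Morita equivalent (see \cite{rw}). In the spectral sequence for
$K_*(Z)$ the differential $H^0(X)\ra H^3(X)$ is multiplication by
$\pm\delta$ (see \cite{ro}), so $K_*(Z)=0$. As $Z$ is of type I, it is
$KK$-contractible.

Let $\Gamma=SL_3(\Z)$ and $C=C^*_r(\Gamma)$. The group $\Gamma$ has
property (T), and $C$ is exact and has a unique tracial state (see
\cite[\S\S 5.4, 12.1]{bo} and \cite{bch}). Let $k\in C\omax C$ be the
image of the Kazhdan projection under $g\mapsto\lambda_g\ot\lambda_g$. It
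is nonzero, because the conjugation representation on $\ell^2(\Gamma)$
has an invariant vector. It lies in $\Nc(C,C)$, because
$\lambda\ot\lambda$ has none. If $f$ is a state with $f(k)=1$, then
$\tau=f(\cdot\ot1)$ is a trace and
$f(\lambda_g\ot\lambda_h)=\tau(\lambda_{gh^{-1}})$. So there is only one
such state, and $k(C\omax C)k=\C k$. Thus $\Nc(C,C)$ has a nonzero
elementary ideal.

Let $A$ be the unitization of $Z\ot C$ and put $D=\Oc(A)$. Then $D$ is
exact, and the maps $\C\ra A\ra D$ are $KK$-equivalences. Since $Z$ is
nuclear, $\Nc(A,C)=Z\ot\Nc(C,C)$. So by Proposition \ref{incl},
$\Nc(D,C)$ has an ideal Morita equivalent to $Z$. In the same way
$\Nc(D^\opp,C)=\Nc(D,C^\opp)^\opp$ is Morita equivalent to $Z^\opp\ot I$,
where $I=\Nc(C^\opp,C)$.

Suppose that $D\cong D^\opp$. Then $Z^\opp\ot I$ has an ideal Morita
equivalent to $Z$. It corresponds to an open set
$W\sub X\times\mathrm{Prim}(I)$ which is homeomorphic to $X$. Each slice
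$W\cap(X\times\{y\})$ is homeomorphic to an open subset of $X$, so it is
open in $W$ by invariance of domain. Since $W$ is compact and connected,
$W=X\times\{y\}$ for a single open point $y$. The ideal is therefore
$Z^\opp\ot I_0$ with $I_0$ simple, and $I_0$ is elementary because the
ideal is of type I. So $Z$ is Morita equivalent to $Z^\opp$, a
contradiction.
\end{proof}

By Theorem \ref{absorb}, $\Oc(D)\not\cong\Oc(D^\opp)$, although both $D$
and $D^\opp$ are exact, satisfy the UCT and have the pointed $K$-theory
of $\C$. So the invariant of \cite[Theorem 3.1]{ku} must be enlarged
outside the nuclear case. Exactness enters the proof of Theorem
\ref{rigid} through the embedding in $\Oc_2$, Theorem \ref{kirch} and
local reflexivity. We do not know whether Theorems \ref{rigid} and
\ref{main} hold without it.

\end{document}
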